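\documentclass[10pt]{amsart}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lsl}{\mathfrak{sl}}

\begin{document}

\title[No small representations]{Finite index subgroups of $\Aut(F_n)$ have no small representations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

Write $F_n$ for the free group with basis $x_1,\dots,x_n$, and $\Mod(S)$ for the mapping class group of an orientable surface $S$ of finite type, possibly with punctures.

\medskip
{\bf Theorem.} There is a constant $\lambda>1$ so that the following hold for all sufficiently large $n$ and for every subgroup $\Gamma$ of finite index in $\Aut(F_n)$.
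\begin{enumerate}
\item[(a)] If $m<n-1$, then every homomorphism $\Gamma\to\GL(m,\C)$ has relatively compact image, and every homomorphism $\Gamma\to\GL(m,\Z)$ has finite image. Here $\Z$ may be replaced by the ring of integers of any number field.
\item[(b)] If $m<n$, then every homomorphism $\Gamma\to\Out(F_m)$ has finite image.
\item[(c)] If $0<-\chi(S)\leq\lambda^n$, then every homomorphism $\Gamma\to\Mod(S)$ has finite image.
\end{enumerate}
\medskip

The same statements follow for finite index subgroups of $\Out(F_n)$. The bound in (b) is clearly sharp. So is the bound in (a), since Grunewald and Lubotzky \cite{gl} found a finite index subgroup of $\Aut(F_n)$ with infinite image in $\GL(n-1,\Z)$.

For the whole group $\Aut(F_n)$, results of this kind are due to Bridson--Vogtmann \cite{bv} and Potapchik--Rapinchuk \cite{pr}; Kielak \cite{ki} reaches a quadratic range for $\Out(F_n)$. Their proofs depend on torsion, which disappears in a subgroup of finite index. Bridson and Vogtmann \cite{bvq} ask whether the statement about $\GL(m,\Z)$ in (a) holds, and whether $\Aut(F_n)$ can have infinite image in a mapping class group when $n\geq4$. For large $n$, the theorem answers the first question. It answers the second only in an exponential range, though for all finite index subgroups. The threshold for $n$ is independent of $\Gamma$, but our proof does not give its value.

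Homomorphisms between groups of this sort tend to send twists to roots of multitwists, or of unipotent matrices; see Bridson \cite{b1}. Margalit and Schleimer \cite{ms} showed that Dehn twists, elementary matrices, and Nielsen transformations do have nontrivial roots, and the classification theorems of Aramayona--Souto \cite{as} and De Pool \cite{dp} work in ranges where roots can be excluded. A subgroup of finite index sees only powers of twists, and these may all be killed. Most of our effort goes into that case, which we treat with a fixed point criterion. We prove the criterion first and then turn to the three kinds of target.

\medskip
\paragraph{\bf Fixed points.}
Put $G_n=\Aut(F_n)$. For $k\leq n$ we regard $G_k$ as a subgroup of $G_n$ fixing $x_{k+1},\dots,x_n$. For $i\neq j$, let $R_{ij}$ and $L_{ij}$ send $x_i$ to $x_ix_j$ and to $x_jx_i$, respectively, and fix the other letters. Let $N_n$ consist of these automorphisms and their inverses. We call them \emph{generators}, with \emph{index set} $\{i,j\}$. They generate the index two subgroup $\SAut(F_n)$, and the finite group of signed permutations of the basis acts transitively on $N_n$ by conjugation.

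Kaluba, Kielak, and Nowak \cite{kkn} proved that these groups have property (T), with a spectral gap that is linear in the rank. That is, there is $\kappa>0$ so that
\begin{equation}\label{gap}
\sum_{s\in N_k}|sv-v|^2\geq\kappa k|v|^2
\end{equation}
whenever $k\geq9$ and $v$ is orthogonal to the invariant vectors in a unitary or orthogonal representation of $\SAut(F_k)$.

\medskip
{\bf Criterion.} There are $k\geq9$ and $\epsilon>0$ so that the following holds for all large $n$. Let $\Gamma<G_n$ have finite index and act by isometries on a Hadamard manifold $M$. Call a coset $\Gamma g$ \emph{good} if $\Gamma\cap gG_kg^{-1}$ fixes a point of $M$. If the proportion of good cosets is at least $1-\epsilon$, then $\Gamma$ fixes a point of $M$.
\medskip

The passage from a local spectral gap to a global fixed point is modeled on the nonlinear forms of Garland's method \cite{wa,in}, and the sorting of pairs of generators by their overlap comes from \cite{kkn}. The new step is Lemma~1 below, which prevents the displacement of a harmonic map from concentrating on the bad cosets.

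\medskip
\paragraph{\bf Almost harmonic maps.}
Suppose that $\Gamma$ has no fixed point in $M$. Give $\Omega=\Gamma\backslash G_n$ the uniform probability measure. Let $Y$ be the space of $\Gamma$--equivariant maps $f:G_n\to M$, with the $L^2$ metric over $\Omega$. This is a Hadamard manifold, a finite product of rescaled copies of $M$. The group $G_n$ acts on it by $(gf)(h)=f(hg)$, with no fixed point.

For $f\in Y$ and $s\in N_n$, put $z_s=\exp_f^{-1}(sf)$. The convex function $\mathcal E(f)=\sum_s d(f,sf)^2$ has gradient $-4\sum_s z_s$. We restrict it to the fixed set of the signed permutations. This is a nonempty complete totally geodesic submanifold, to which the gradient is tangent. On it all the $z_s$ have the same length $\ell>0$. By Ekeland's variational principle, the gradient of $\sqrt{\mathcal E}$ takes arbitrarily small values there. So we may choose $f$, fixed by the signed permutations, with
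\[ \Big|\sum_{s\in N_n}z_s\Big|\leq\ell. \]
We call such a map \emph{almost harmonic}.

For $g,g'\in G_n$ define a function on $\Omega$ by $D_{g,g'}(\Gamma h)=d(f(hg),f(hg'))$. For the action of $G_n$ on $L^2(\Omega)$ by right translation we have $hD_{g,g'}=D_{hg,hg'}$. Put $h_s=D_{1,s}$, so that $\|h_s\|=\ell$. If $\pi$ is a signed permutation, then $\pi h_s=h_{\pi s\pi^{-1}}$. Define the \emph{corner} at $g$ between generators $s$ and $t$ to be
\[ p^g_{s,t}=\tfrac12\big(D_{g,gs}^2+D_{g,gt}^2-D_{gs,gt}^2\big). \]
Then $|p^g_{s,t}|\leq D_{g,gs}D_{g,gt}$. The integral of $p^g_{s,t}$ does not depend on $g$, and by comparison of angles it is at most $\langle z_s,z_t\rangle$. Let $P(s,t)$ be the sum of the integrals of the four corners $p^1_{s^{\pm1},t^{\pm1}}$.

Consider a quadrilateral in $M$ with opposite sides of lengths $l_1,l_1'$ and $l_2,l_2'$. The sum of its corners is the sum of the squares of its sides minus the sum of the squares of its diagonals. Reshetnyak's inequality \cite[Section 2.1]{ks} says that
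\begin{equation}\label{quad}
\text{sum of the corners}\ \geq\ \max\big\{(l_1-l_1')^2,\ (l_2-l_2')^2\big\}.
\end{equation}
Applied to the quadrilateral $(1,s,st,t)$, this gives
\begin{equation}\label{comm}
P(s,t)\geq\|th_s-h_s\|^2\qquad\text{if $s$ and $t$ commute.}
\end{equation}

For a pair of indices $e$, let $u_e$ be the sum of the eight vectors $z_s$ with index set $e$. By symmetry, $\langle u_e,u_{e'}\rangle$ takes values $\sigma$, $\alpha$, and $\beta$ according as $e$ and $e'$ share two, one, or no indices. We have $0\leq\sigma\leq64\ell^2$, and $\beta\geq0$ by \eqref{comm}. Expanding $|\sum_eu_e|^2\leq\ell^2$ and $|\sum_{e\ni1}u_e|^2\geq0$ gives
\[ \sigma+2(n-2)\alpha+\tbinom{n-2}{2}\beta\leq\ell^2,\qquad \sigma+(n-2)\alpha\geq0. \]
Hence, with absolute implied constants,
\begin{equation}\label{small}
|\alpha|=O(\ell^2/n),\qquad\beta=O(\ell^2/n^2).
\end{equation}
The second estimate and \eqref{comm} show that
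\begin{equation}\label{far}
\|th_s-h_s\|=O(\ell/n)\qquad\text{if $s$ and $t$ have disjoint index sets.}
\end{equation}

To use the first estimate, put $y_s=z_s+z_{s^{-1}}$ and expand $\alpha$ as a sum of sixteen terms $\langle y_s,y_t\rangle$. Two of them equal $\langle y_{R_{12}},y_{R_{13}}\rangle$, which is at least $-4\ell^2/(n-2)$ because $|\sum_jy_{R_{1j}}|^2\geq0$. Sorting the other fourteen by symmetry, we find
\begin{equation}\label{adj}
2P(R_{12},L_{13})+4P(R_{21},R_{31})+8P(R_{12},R_{23})\leq O(\ell^2/n).
\end{equation}

\medskip
\paragraph{\bf Spreading of displacement.}
The last term on the left of \eqref{adj} can be negative. We will see that it is nonnegative in the limit if the displacement concentrates on few cosets, and that this leads to a contradiction.

\medskip
{\bf Lemma 1.} There is $\delta>0$ so that $\int h_s\geq\delta\ell$ for all large $n$, all $\Gamma$ and $M$ as above, and all almost harmonic maps.

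\begin{proof}
If not, there is a sequence of examples with $n\to\infty$, scaled so that $\ell=1$, in which $\int h_s\to0$.

Let $\bar h$ be the average of the $h_s$ over $N_n$. Only a proportion $O(1/n)$ of the generators share an index with a given generator $t$, so \eqref{far} gives $\|t\bar h-\bar h\|=O(1/n)$. As $\bar h$ is fixed by the signed permutations, its projection to the $\SAut(F_n)$--invariant functions is the constant $\int h_s$. Now \eqref{gap} gives $\|\bar h\|\to0$. If $s$ and $t$ have disjoint index sets, then $\|\bar h\|^2=\langle h_s,h_t\rangle+O(1/n)$ by symmetry. Thus $\langle h_s,h_t\rangle\to0$.

\smallskip
\emph{The limit.} The group $G_\infty=\bigcup G_n$ acts by lattice isometries on an ultraproduct of the spaces $L^2(\Omega)$. Consider the closed sublattice generated by the elements $D_{g,g'}$. It is invariant and separable. By Kakutani's theorem \cite[Section 1.b]{lt} it has the form $L^2(\Omega_\infty,\nu)$ for a standard measure space. The action is then $(g\phi)(\omega)=r_g(\omega)\phi(\omega g)$, for a nonsingular right action on $\Omega_\infty$ and positive functions $r_g$. We ignore null sets from now on.

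Inner products pass to the limit. So do homogeneous pointwise inequalities among finitely many $D_{g,g'}$, by the functional calculus for Banach lattices \cite[Section 1.d]{lt}. Thus $D$ is, at each point of $\Omega_\infty$, a pseudometric on $G_\infty$ satisfying \eqref{quad}. The inequality \eqref{comm} still holds, and \eqref{far} and \eqref{adj} hold with zero on the right. By the triangle inequality, the supports of the translates of the $h_s$ cover $\Omega_\infty$.

There is no nonzero $G_\infty$--invariant function $\phi$. Indeed, $|\phi|$ would have the same inner product with every translate of every $h_s$. Infinitely many of these are orthonormal, so the inner product is zero, and $\phi$ vanishes on all of their supports.

\smallskip
\emph{Labels.} For a finite set $J$ of indices, let $G^J<G_\infty$ consist of the automorphisms that fix the letters indexed by $J$ and preserve the subgroup generated by the others. Let $\Omega_J$ be the union of the supports of the $G^J$--invariant functions. These sets increase with $J$, and $\Omega_\emptyset$ is null. If $s$ has index set $e$, then $h_s$ is supported in $\Omega_e$ by \eqref{far}. Each translate of $h_s$ is likewise supported in some $\Omega_J$, so these sets cover $\Omega_\infty$.

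We claim that $\Omega_J\cap\Omega_{J'}=\Omega_{J\cap J'}$. As $\Omega_{J\cap J'}$ is $G^J$--invariant, it is enough to show that $\langle\phi,\phi'\rangle=0$ when $\phi\geq0$ is $G^J$--invariant and vanishes on $\Omega_{J\cap J'}$, and $\phi'\geq0$ is $G^{J'}$--invariant. Choose permutations $\pi_i$ that fix $J'$ pointwise and carry $J\smallsetminus J'$ off to infinity. Any weak limit of the $\pi_i\phi$ is $G^{J\cap J'}$--invariant and vanishes on $\Omega_{J\cap J'}$, and so it is zero. Hence $\langle\phi,\phi'\rangle=\langle\pi_i\phi,\phi'\rangle\to0$, proving the claim.

Each point $\omega$ therefore has a \emph{label} $I(\omega)$, the least $J$ with $\omega\in\Omega_J$. Labels are finite and nonempty. If $s$ is a generator with index set $e$, then:
\begin{enumerate}
\item[(i)] $h_s(\omega)=0$ unless $I(\omega)\subset e$;
\item[(ii)] $I(\omega s)$ and $I(\omega)$ agree outside $e$, and they are equal if either one misses $e$;
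\item[(iii)] if $I(\omega)\cap e$ is a single index, then that index lies in $I(\omega s)$.
\end{enumerate}
We have already seen (i). Rule (ii) holds because $s$ preserves $\Omega_J$ whenever $J$ contains $e$ or is disjoint from $e$.

If (iii) fails, then by (ii) the generator $s$ exchanges one index of $e$ for the other on a set of positive measure. Say $s$ multiplies $x_i$ by $x_j^{\pm1}$. Replacing $s$ by its inverse if need be, we may assume that $j$ is exchanged for $i$. Write $s_i=s$, and let $s_{i'}$ be its conjugate by the transposition $(i\,i')$. For some finite $J$ containing $j$ but not $i$, the set
\[ Z_i=\{\omega : I(\omega)=J,\ I(\omega s_i)=(J\smallsetminus\{j\})\cup\{i\}\} \]
has positive measure. Choose a $G^J$--invariant function $\phi$ with support $\Omega_J$. The measure $\phi^2\nu$ is finite and $G^J$--invariant, so it gives the same positive mass to all the sets $Z_{i'}$ with $i'\notin J$. Two of them, say $Z_i$ and $Z_{i'}$, must then meet in positive measure. For $\omega$ in both, (ii) shows that $I(\omega s_is_{i'})$ contains $i$, while $I(\omega s_{i'}s_i)$ does not. As $s_i$ and $s_{i'}$ commute, this is absurd. So (iii) holds.

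\smallskip
\emph{The pentagon.} Put $a=R_{12}$, $b=R_{23}$, and $c=R_{13}$. Then $ba=acb=abc$. The function
\[ q=p^1_{a,b}+p^a_{a^{-1},b}+p^b_{a,b^{-1}}+p^{ba}_{a^{-1},b^{-1}} \]
has integral $P(a,b)$. By (i), we have $q(\omega)=0$ unless one of the points $\omega$, $\omega a$, $\omega b$, $\omega ba$ has label $\{2\}$.

Suppose that one of them does. We check that $2$ lies in both $I(\omega a)$ and $I(\omega ba)$. If $\omega$ or $\omega b$ has label $\{2\}$, then by (ii) and (iii) both of their labels contain $2$ and omit $1$, and we apply (iii) to $a$. If $I(\omega a)=\{2\}$, then $2$ lies in $I(\omega ab)$, and so in $I(\omega abc)=I(\omega ba)$. If $I(\omega ba)=\{2\}$, then $2$ lies in $I(\omega bab^{-1})=I(\omega ac)$, and so in $I(\omega a)$.

Rule (i) now gives $D_{a,ac}(\omega)=D_{ab,ba}(\omega)=0$. So $q(\omega)$ is the sum of the corners of the quadrilateral $(1,a,ba,b)$, and \eqref{quad} gives
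\[ q\geq\max\{(bh_a-h_a)^2,\ (ah_b-h_b)^2\}\quad\text{at }\omega. \]

Thus $q\geq0$ everywhere. All three terms of \eqref{adj} are now nonnegative, so they vanish. It follows that $bh_a=h_a$ and $ah_b=h_b$ on $\Omega_{\{2\}}$. It also follows, using \eqref{comm} and symmetry, that $R_{32}$ and $L_{32}$ fix $h_a$, and that $L_{21}$ fixes $h_b$.

Let $\phi$ be the product of $h_a$ with the indicator function of $\{1\notin I\}$. It is supported in $\Omega_{\{2\}}$, and by (ii) it is fixed by $R_{32}$ and $L_{32}$. The function $b\phi$ agrees with $\phi$ on $\Omega_{\{2\}}$ and has the same norm, so $b\phi=\phi$. Now $R_{32}R_{23}^{-1}L_{32}$ is a signed transposition of $x_2$ and $x_3$. Hence $\phi$ is also supported in $\Omega_{\{3\}}$, and so $\phi=0$.

In the same way, the product of $h_b$ with the indicator function of $\{3\notin I\}$ is fixed by $L_{21}$ and by $a$. It is fixed by the inversion of $x_1$, and hence by $L_{12}$. Since $L_{12}L_{21}^{-1}R_{12}$ is a signed transposition of $x_1$ and $x_2$, this function vanishes too. By symmetry, rule (i) improves to the statement that $h_s(\omega)=0$ unless $I(\omega)=e$.

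Finally, suppose that $D_{a,ac}(\omega)>0$. Then $I(\omega a)=I(\omega ac)=\{1,3\}$. By (iii), we have $1\in I(\omega)$ and $3\in I(\omega acb)=I(\omega ba)$. These four facts show that $D_{a,1}$, $D_{ac,ba}$, $D_{1,b}$, and $D_{ba,b}$ vanish at $\omega$, contradicting the triangle inequality. So $D_{a,ac}=0$. But its norm is $1$.
\end{proof}

\paragraph{\bf Proof of the criterion.}
Put $\epsilon=\delta^2/4$, and fix $k\geq9$ with $\kappa\delta^2(k-1)>528$. Suppose that $\Gamma$ has no fixed point, and take an almost harmonic map $f$. Let $z=\sum_{s\in N_k}z_s$. By \eqref{small}, for large $n$ we have
\[ |z|^2\leq33k^2\ell^2. \]

The set $U\subset\Omega$ of good cosets is $G_k$--invariant, and $G_k$ has a fixed point in the corresponding factor $Y_U$ of $Y$. Let $f_U$ be the component of $f$ in $Y_U$, and put $\mathcal E_U=\sum_{s\in N_k}d(f_U,sf_U)^2$. By Lemma~1 and the Cauchy--Schwarz inequality,
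\[ d(f_U,sf_U)\geq\int_Uh_s\geq(\delta-\sqrt\epsilon)\ell=\delta\ell/2. \]
Since $N_k$ has $4k(k-1)$ elements, $\mathcal E_U\geq k(k-1)\delta^2\ell^2$.

Let $o\in Y_U$ be the fixed point of $\SAut(F_k)$ nearest to $f_U$, and let $v=\exp_o^{-1}(f_U)$. Then $v$ is orthogonal to the invariant vectors of the tangent space at $o$. The exponential map does not decrease distances, so \eqref{gap} gives $\mathcal E_U\geq\kappa k|v|^2$. Convexity along the geodesic from $o$ to $f_U$ gives $\mathcal E_U\leq4|z||v|$. Therefore
\[ |z|^2\geq\kappa k\,\mathcal E_U/16\geq\kappa\delta^2k^2(k-1)\ell^2/16>33k^2\ell^2, \]
a contradiction. \qed

\medskip
\paragraph{\bf Roots of unipotents.}
Given any basis of $F_n$, a letter $x$, and a word $w$ in the other letters, let $T_{x,w}$ send $x$ to $xw$ and fix the other letters. The map $w\mapsto T_{x,w}$ is a homomorphism. We call $T_{x,w}$ a \emph{twist} if $w$ omits at least two letters besides $x$.

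Let $\theta$ be a homomorphism from $\Gamma$ to $\GL(m,\C)$ or to $\Mod(S)$, where $\chi(S)<0$. In proving the theorem we are free to shrink $\Gamma$, so we assume that it is normal in $G_n$. In the linear case we also assume that no element of $\theta(\Gamma)$ has a nontrivial root of unity as an eigenvalue \cite[Theorem 6.11]{ra}. In the other case we assume that $\theta(\Gamma)$ is torsion free and consists of pure mapping classes \cite{iv}.

The next lemma adapts an argument that Bridson \cite{b2} gave for Nielsen transformations.

\medskip
{\bf Lemma 2.} If $T\in\Gamma$ is a twist, then $\theta(T)$ is unipotent in the linear case, and trivial in the case of $\Mod(S)$.

\begin{proof}
Write $T=T_{y_1,w}$, where $w$ omits the letters $y_1,y_2,y_3$, and put $T_i=T_{y_i,w}$. These commute. Using the letters $y_jy_i^{-1}$, we see that the elements $T_i$, the elements $T_iT_j$ with $i\neq j$, and $T_1T_2T_3$ are all conjugate in $G_n$.

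Let $\tau\geq0$ be a class function on the target that is a quadratic form on each abelian subgroup. Let $N$ be the index of $\Gamma$, and put
\[ Q(g)=\sum_{\Gamma h\in\Gamma\backslash G_n}\tau\big(\theta(hg^Nh^{-1})\big). \]
This is a function of the same kind on $G_n$. So
\[ Q(T)=Q(T_1T_2T_3)=\sum_{i<j}Q(T_iT_j)-\sum_iQ(T_i)=0. \]

In the linear case, take $\tau=\sum(\log|\mu|)^2$, where $\mu$ runs over the eigenvalues and $|\cdot|$ is any absolute value on the field $\C$. A number of norm one for every absolute value is a root of unity. So $\theta(T)$ is a root of a unipotent matrix, and by our assumption it is unipotent.

For $\Mod(S)$, first take $\tau$ to be the sum of the squares of the logarithms of the dilatations of the pseudo-Anosov pieces. This is quadratic on abelian groups of pure classes \cite{blm}. We find that all the classes $\theta(hT_i^Nh^{-1})$ are multitwists. Now repeat the argument, with $\tau$ the sum of the squares of the exponents of a multitwist. This gives $\theta(T)^N=1$, and so $\theta(T)=1$.
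\end{proof}

\paragraph{\bf Commuting factors.}
We say that $\theta$ \emph{kills twists} if it is trivial on every twist that lies in $\Gamma$. Let $k$ be as in the criterion, and put $\lambda=2^{1/(2k)}$.

\medskip
{\bf Lemma 3.} Suppose that $n$ is large, that $\theta$ kills twists, and that $m\leq\lambda^n$ or $-\chi(S)\leq\lambda^n$, as appropriate. Then every finite dimensional complex representation of a finite index subgroup of $\theta(\Gamma)$ has relatively compact image.

\begin{proof}
Let $F_n=A*B$, where $A$ has rank $k$. Regard $\Aut(A)$ as a subgroup of $G_n$ fixing $B$, and put $H(A)=\theta(\Gamma\cap\Aut(A))$.

We claim that $H(A)$ does not depend on $B$. It is standard that the pointwise stabilizer of $A$ is generated by $\Aut(B)$ and the twists $T_{y,a}$, where $y$ is a letter of $B$ and $a\in A$. So any two complements of $A$ are joined by steps that replace $B$ with $T_{y,a}(B)$, for some basis of $B$. Such a step conjugates $\Aut(A)$ by $T_{y,a}$. For $\varphi\in\Gamma\cap\Aut(A)$, the commutator
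\[ T_{y,a}\,\varphi\, T_{y,a}^{-1}\,\varphi^{-1}=T_{y,\,a\varphi(a)^{-1}} \]
is a twist lying in $\Gamma$, so $\theta$ kills it. This proves the claim. It follows that $H(A)$ and $H(A')$ commute whenever $A*A'$ is a free factor of $F_n$.

Let $r=\lfloor n/k\rfloor$, and name $rk$ of the letters $x_{i,j}$, with $i\leq r$ and $j\leq k$. For a nonempty set $J\subset\{1,\dots,r\}$, let $A_J$ be generated by the $k$ ordered products $\prod_{i\in J}x_{i,j}$. If $J\neq J'$, then $A_J*A_{J'}$ is a free factor. To see this, suppose that $i\in J\smallsetminus J'$ and pick $i'\in J'$. We may replace each $x_{i,j}$ by the product over $J$, and then each $x_{i',j}$ by the product over $J'$, and still have a basis. Thus, for every $g\in G_n$, the $2^r-1$ groups $H(gA_J)$ commute with each other.

These groups have property (T). By the Tits alternative, which holds in $\Mod(S)$ as well \cite{iv}, each infinite one contains a nonabelian free group. Commuting nonabelian free groups generate their direct product. In $\GL(m,\C)$ such a product has at most $m$ factors, as they give commuting nonzero semisimple Lie algebras. In $\Mod(S)$ it has at most $-\frac32\chi(S)$ factors, by the bound on the rank of abelian subgroups \cite{blm}.

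Averaging over $g$, we see that $\theta(\Gamma\cap gG_kg^{-1})$ is infinite for a proportion of the cosets at most $\frac32\lambda^n/(2^r-1)$. This is less than $\epsilon$ for large $n$, and the proportion is unchanged on passing to a finite index subgroup of $\Gamma$. Given a representation of dimension $d$, we apply the criterion with $M=\GL(d,\C)/\mathrm U(d)$.
\end{proof}

\paragraph{\bf Homological representations.}
When a twist survives, we will find inside $\theta$ one of the representations of Grunewald and Lubotzky. They determine the image under a redundancy hypothesis on the finite quotient \cite{gl}. We need only the Zariski closure, but we need it for every finite quotient.

\medskip
{\bf Lemma 4.} Let $D$ be a free group of finite rank at least five, and let $V$ be an irreducible complex representation of $D$ with finite image. Let $\Lambda<\Aut(D)$ have finite index and act trivially on that image. Then the Lie algebra $\g$ of the Zariski closure of $\Lambda$, acting on $E=H^1(D;V)$, contains $\lsl(E)$.

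\begin{proof}
Let $K$ be the kernel of the representation. Fix a basis of $D$ and an invariant Hermitian form on $V$. For a letter $x$ and $v\in V$, let $v^x$ be the cocycle with value $v$ at $x$ and zero at the other letters. Suppose that $w\in K$ omits $x$. The automorphism $x\mapsto wx$ acts on $E$ as $1+X_{x,w}$, where $X_{x,w}(c)=c(w)^x$. As $X_{x,w}^2=0$ and a power of the automorphism lies in $\Lambda$, we have $X_{x,w}\in\g$.

Let $B$ be generated by two of the letters. For each other letter $x$, let $\Theta_x$ be the space of linear maps $\vartheta:H^1(B;V)\to V$ for which $c\mapsto\vartheta(c|_B)^x$ lies in $\g$. Let $\Theta$ be the intersection of the $\Theta_x$. It contains the evaluation at each element of $K\cap B$, so its members have no common kernel.

Let $x,y,z$ be distinct letters outside $B$. Put $C=\langle B,y,z\rangle$, and let $\mathcal A\subset\End(V)$ be the semisimple algebra spanned by $C$. We claim that
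\begin{equation}\label{theta}
\mathcal A\,(\Theta_y\cap\Theta_z)\subset\Theta_x.
\end{equation}
Take $\vartheta\in\Theta_y\cap\Theta_z$ and $w\in K\cap C$. Let $\partial_yw\in\mathcal A$ be the Fox derivative, so that $v^y(w)=(\partial_yw)v$. The bracket of $X_{x,w}$ with $c\mapsto\vartheta(c|_B)^y$ shows that $(\partial_yw)\vartheta\in\Theta_x$. The same holds for $\partial_zw$. The span of all these derivatives is a left ideal of $\mathcal A$, as we see by conjugating $w$.

If this ideal is proper, it kills some nonzero $v\in V$. Then $v^y$ and $v^z$ vanish on $K\cap C$, so they are coboundaries on $C$. Hence $v=yu-u=zu'-u'$ for some $u,u'\in V$ with $zu=u$. It follows that $v$ is orthogonal to $u$, and so $|u|^2=|yu|^2=|u|^2+|v|^2$. This contradiction proves \eqref{theta}.

By \eqref{theta}, any two of the $\Theta_x$ intersect in $\Theta$, and $t\Theta\subset\Theta_x$ for every letter $t\neq x$. So $\Theta$ is invariant under $D$, and hence under $\End(V)$. Having no common kernel, it consists of all linear maps. Let $E_B$ be the kernel of the restriction $E\to H^1(B;V)$; it is spanned by the $v^x$ with $x$ outside $B$. We have shown that $\g$ contains $e\otimes\xi$ whenever $e\in E_B$ and $\xi\in E^*$ vanishes on $E_B$. This applies to every free factor $B$ of rank two.

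Next, no nonzero class lies in every $E_B$. Here we use a theorem of Boggi, Putman, and Salter \cite{bps}: the rational homology of a finite branched cover of a closed oriented surface is spanned by lifts of loops that lie in three-holed spheres missing the branch points. Regard $D$ as the fundamental group of a punctured sphere, and take a finite regular cover, branched at every puncture, whose group lies in $K$. The loops about the punctures and the groups of three-holed spheres all lie in free factors of rank two. So a class in every $E_B$ vanishes on the cover, and is zero.

Let $B'$ be generated by two letters outside $B$. Then $E=E_B+E_{B'}$ and $E_{B'}\neq E$. A nonzero $\g$--invariant subspace contains some $E_B$, hence also $E_{B'}$. So $\g$ is irreducible.

Fix $\xi\neq0$ vanishing on $E_B$. Choose $e\in E_B$, and $\xi'$ vanishing on $E_{B'}$, with $\xi'(e)=1$. For $e'\in E_{B'}\cap\ker\xi$ we have $[e'\otimes\xi',e\otimes\xi]=e'\otimes\xi$. Thus $\g$ contains $\ker\xi\otimes\xi$. Being irreducible, $\g\cap\lsl(E)$ is semisimple, and so is closed under adjoints for some Hermitian form on $E$. The space $\ker\xi\otimes\xi$ and its adjoint generate $\lsl(E)$.
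\end{proof}

\paragraph{\bf Matrix groups.}
Let $\theta:\Gamma\to\GL(m,\C)$ be normalized as before Lemma~2.

\medskip
{\bf Lemma 5.} Suppose that $n\geq8$, that $m\leq n-1$, and that $\theta$ does not kill twists. Then the Lie algebra of the Zariski closure of $\theta(\Gamma)$ contains $\lsl_3\oplus\lsl_{n-4}$. In particular, $m=n-1$.

\begin{proof}
There is a splitting $F_n=D*C$, with $D$ of rank $n-3$, and a letter $x$ of $C$ so that $\theta$ is nontrivial on some $T_{x,w}\in\Gamma$ with $w\in D$. Put $\Gamma_D=\Gamma\cap\Aut(D)$ and $K=\{w\in D:T_{x,w}\in\Gamma\}$. Since $\Gamma$ is normal, $K$ is a characteristic subgroup of finite index in $D$, and $\Gamma_D$ acts trivially on $D/K$.

By Lemma~2, the Zariski closure $U$ of $\{\theta(T_{x,w}):w\in K\}$ is a nontrivial unipotent group. It is normalized by the Zariski closure of $\theta(\Gamma_D)$. As a $\Gamma_D$--module, the dual of $U/[U,U]$ embeds in
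\[ H^1(K;\C)=\bigoplus_VH^1(D;V)\otimes V^*, \]
where $V$ runs over the irreducible representations of $D/K$. Each $H^1(D;V)$ is irreducible by Lemma~4. So for some $V$, the action of $\Gamma_D$ on $H^1(D;V)$ factors through an algebraic representation of the Zariski closure of $\theta(\Gamma_D)$. By Lemma~4 and Levi's theorem, the Lie algebra of this closure contains a copy of $\lsl(H^1(D;V))$. As
\[ n-1\geq m\geq\dim H^1(D;V)\geq(n-4)\dim V, \]
the representation $V$ is a character, and the Lie algebra contains $\lsl_{n-4}$.

Choose a basis $y_1,\dots,y_{n-3}$ of $D$ so that $V$ is trivial on all but the last letter, and extend it by a basis of $C$. Put $A=\langle y_1,y_2,y_3\rangle$ and $B=\langle y_4,\dots,y_n\rangle$, and define $\Gamma_A$ and $\Gamma_B$ using the splitting $A*B$. Restriction maps $H^1(D;V)$ onto $H^1(A;\C)$, so the Lie algebra of the closure of $\theta(\Gamma_A)$ contains $\lsl_3$.

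The twist $T_{y_1,y_4}$ acts with infinite order on $H^1(D;V)$, so $\theta$ does not kill its nontrivial powers in $\Gamma$. The first two paragraphs therefore apply to $B$ in place of $D$, and the Lie algebra of the closure of $\theta(\Gamma_B)$ contains $\lsl_{n-4}$. The groups $\Gamma_A$ and $\Gamma_B$ commute. Lastly, a faithful representation of $\lsl_3\oplus\lsl_{n-4}$ has dimension at least $n-1$.
\end{proof}

Now suppose that $m<n-1$. Then $\theta$ kills twists by Lemma~5, so its image is relatively compact by Lemma~3. If the entries are integers of a number field, we apply this to every complex embedding of the field and conclude that the image is finite. This proves (a).

\medskip
\paragraph{\bf Outer automorphism groups.}
Consider a homomorphism $\Gamma\to\Out(F_m)$ with $m<n$, and let $\theta$ be its composition with the map to $\GL(m,\Z)$. The kernel of $\Out(F_m)\to\GL(m,\Z)$ is residually torsion free nilpotent \cite{bl}, so it has no nontrivial subgroup with property (T). Thus, as in the work of Bridson and Wade \cite{bw}, it is enough to show that $\theta$ has finite image. For $m<n-1$ this is (a).

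Suppose then that $m=n-1$ and that $\theta(\Gamma)$ is infinite. Normalize $\theta$ as before, and let $\g\subset\lsl_m$ be the Lie algebra of the Zariski closure. If $\g$ were reducible, we could apply (a) to the composition factors of a finite index subgroup. All eigenvalues would then have modulus one, and so be roots of unity. The image would be unipotent, contrary to property (T). So $\g$ is irreducible, and hence semisimple. By Lemmas~3 and~5, its rank is at least $m-2$. For large $m$ this forces $\g=\lsl_m$. By strong approximation \cite{mvw}, the reduction of $\theta(\Gamma)$ modulo any large prime $p$ contains $\SL(m,\Z/p)$.

Fix a nonzero class $\eta\in H^1(F_m;\Z/p)$ and a primitive $p$th root of unity $\zeta$. Let $F_m$ act on $\Z[\zeta]$ through the character $\zeta^\eta$. The cocycles form a free $\Z[\zeta]$--module of rank $m$. Its quotient $L$ by the cocycle $(\zeta^\eta-1)/(\zeta-1)$ is free of rank $n-2$. The stabilizer of $\eta$ in $\Aut(F_m)$ acts on $L$, with inner automorphisms acting as powers of $\zeta$, and
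\[ L/(\zeta-1)L\cong H^1(F_m;\Z/p)/\langle\eta\rangle. \]

Let $\Delta<\GL(L)$ be induced by the automorphisms that fix $\eta$ and whose outer classes come from $\Gamma$. A torsion free subgroup of finite index in $\Delta$ embeds in $\Delta/\langle\zeta\rangle$, so it is a quotient of a finite index subgroup of $\Gamma$. By (a), the group $\Delta$ is finite. By Jordan's theorem, it has an abelian subgroup whose index is bounded independently of $p$. But its reduction modulo $\zeta-1$ contains $\SL(n-2,\Z/p)$. For large $p$ this is a contradiction, which proves (b).

\medskip
\paragraph{\bf Mapping class groups.}
Let $\theta:\Gamma\to\Mod(S)$ be normalized as before, with $0<-\chi(S)\leq\lambda^n$. By Lemma~2 it kills twists. Suppose that its image is infinite. By property (T) the image is not abelian, so it contains a class $\varphi$ with a pseudo-Anosov piece \cite{iv}. Liu \cite{liu} proved that such a class has a lift to a finite cover of $S$ whose action on first homology has an eigenvalue of modulus greater than one.

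Passing to a further cover and to a power of $\varphi$, we may take the cover to be characteristic. The lifts of all mapping classes then act on its integral homology. Those acting through a fixed torsion free congruence subgroup are determined on homology by their images in $\Mod(S)$, since the deck group is finite. This defines an integral representation of a finite index subgroup of $\Mod(S)$, in which a power of $\varphi$ has unbounded image. That contradicts Lemma~3, and proves (c). \qed

\end{document}
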